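\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\MinA}{MinA}
\DeclareMathOperator{\ison}{IN}
\DeclareMathOperator{\Ric}{Ric}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Width and scalar curvature]{A width--volume inequality for three-manifolds in terms of scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

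\begin{document}

\begin{abstract}
We bound the min-max width of a closed oriented three-manifold in terms of its volume, its number of $\Sp^1\times\Sp^2$ summands, and the $L^{3/2}$ norm of the negative part of its scalar curvature. We also show that every closed oriented three-manifold with nonnegative scalar curvature contains a closed embedded minimal surface of area at most $C\,\mathrm{Vol}^{2/3}$, where $C$ is an absolute constant. The proofs apply Stern's inequality to a harmonic function which exists whenever a small sweepout does not.
\end{abstract}

\maketitle

\section{Introduction}

A space of small volume ought to be easy to cut. Several theorems make this expectation precise. Guth proved that a bounded open subset of $\R^n$ can be swept out by hypersurfaces of area at most $C_n\mathrm{Vol}^{(n-1)/n}$ \cite{Guth}. Balacheff--Sabourau proved that a closed surface of genus $\gamma$ can be swept out by cycles of length at most $C\sqrt{(1+\gamma)\mathrm{Area}}$ \cite{BS}. Inequalities of this kind are especially useful because min-max theory converts them into bounds on the size of a minimal hypersurface.

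In dimension three the expectation is false. Papasoglu--Swenson constructed metrics of unit volume on $\Sp^3$ in which bisecting the volume takes arbitrarily large area \cite{PS}. Some hypothesis is therefore needed, and a lower bound on the Ricci curvature is known to suffice. Glynn-Adey--Liokumovich showed that if $\Ric\geq-K$, then the width is at most $C_n(\mathrm{Vol}^{(n-1)/n}+\sqrt K\,\mathrm{Vol})$, and they also treated metrics conformal to these \cite{GAL}. The case $\Ric\geq0$ was obtained independently by Sabourau \cite{Sab}. Both proofs rest on the Bishop--Gromov inequality. Without curvature assumptions, Nabutovsky--Rotman bound the least area of a minimal surface using additional data such as filling functions \cite{NR}.

The problem we address is whether scalar curvature can take the place of Ricci curvature. A \emph{positive} lower bound on the scalar curvature is known to control areas, by the work of Marques--Neves \cite{MN}, Song \cite{Song1}, and Liokumovich--Maximo \cite{LM}. These estimates do not improve as the volume shrinks, and they degenerate as the lower bound tends to zero. To our knowledge, a bound in terms of volume was not known even for metrics of positive scalar curvature on $\Sp^3$.

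The same question arises in the Gromov--Sormani compactness program \cite{Sor}. There one assumes a lower bound on $\MinA$, the infimum of the areas of closed embedded minimal surfaces, with the intention of preventing collapse. That it does so was verified for rotationally symmetric metrics by Park--Tian--Wang \cite{PTW}, and for warped products over the round $\Sp^2$ by Tian--Wang \cite{TW}. In the formulation of Basilio--Dodziuk--Sormani \cite[Conjecture 1.1]{BDS}, a lower volume bound is imposed as a separate hypothesis.

We answer both questions in dimension three. Let $W(M,g)$ be the width (Definition \ref{def:width}), let $R_g^-=\max\{-R_g,0\}$, and let $b(M)$ be the number of $\Sp^1\times\Sp^2$ summands in the prime decomposition of $M$.

\begin{theorem}\label{thm:width}
There is an absolute constant $C$ such that every closed, connected, oriented Riemannian three-manifold satisfies
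\begin{equation}
W(M,g)\leq C\,|M|_g^{2/3}\left(1+b(M)+\int_M(R_g^-)^{3/2}\,dV_g\right)^{1/3}.
\end{equation}
\end{theorem}

The dependence on each of the last two terms has the optimal order, see Remark \ref{rem:sharp}. If we only ask for a small minimal surface, then the topology drops out.

\begin{theorem}\label{thm:mina}
There is an absolute constant $C$ such that every closed, connected, oriented Riemannian three-manifold satisfies
\begin{equation}
\MinA(M,g)\leq C\,|M|_g^{2/3}\left(1+\int_M(R_g^-)^{3/2}\,dV_g\right)^{1/3}.
\end{equation}
\end{theorem}

Two consequences follow at once. The first says that the $\MinA$ hypothesis always prevents the volume from collapsing.

\begin{corollary}\label{cor:collapse}
There is an absolute constant $c>0$ such that a closed oriented three-manifold with $R_g\geq0$ and $\MinA(M,g)\geq A$ has volume at least $cA^{3/2}$.
\end{corollary}

The second limits how well connected a three-manifold can be. We write $\ison_\alpha(M,g)$ for the infimum of $|\partial E|/\min\{|E|,|E^c|\}^{1/\alpha}$ over $E\subset M$.

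\begin{corollary}\label{cor:ison}
For $(M,g)$ as in Theorem \ref{thm:width} we have
\begin{equation}
\ison_{3/2}(M,g)^3\leq C\left(1+b(M)+\int_M(R_g^-)^{3/2}\,dV_g\right).
\end{equation}
\end{corollary}

Our starting point is an idea of Bryden--Chen \cite{BC}. In their study of the stability of flat three-tori, they use Stern's inequality \cite{Stern}, together with topological control of the level sets, to pass from an $L^2$ bound on the gradient of a harmonic function to an $L^3$ bound. We use such an estimate in a different way. If the $L^2$ norm of a gradient is prescribed and its $L^3$ norm is bounded above, then H\"older's inequality bounds the \emph{volume} from below. Bryden--Chen obtain their harmonic functions from the cohomology of the torus. We have no cohomology to use, so we build one from the assumption that the manifold is hard to sweep out.

Several other ingredients are adapted from earlier work. The differential inequality in Corollary \ref{cor:ode} is the one behind the Green's function monotonicity formulas of Munteanu--Wang \cite{MW} and Agostiniani--Mazzieri--Oronzio \cite{AMO}. See Carron \cite{Car} for a version involving the $L^{3/2}$ norm of $R^-$ and a Sobolev inequality, and Shi \cite{Shi} for a related volume estimate by inverse mean curvature flow. Our harmonic function comes from Beurling's method of maximal subsolutions \cite{Beu}, with the regularization of Berestycki--Caffarelli--Nirenberg \cite{BCN}. The obstruction to a sweepout is recorded by a tangle, a notion taken from the graph theory of Robertson--Seymour \cite{RS}. The induction in Section \ref{sec:sweep} combines separator arguments in the style of Lipton--Tarjan \cite{LT} with the uncrossing of perimeters used in \cite{CL}, and with cutting along stable minimal surfaces as in \cite{LM,Song2}.

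We do not find the best constants, and we treat only the first width. Unlike the estimate in \cite{GAL}, ours involves the metric itself and not just its conformal class.

\section{Background}

\begin{notation}
Throughout, $(M,g)$ is a closed, connected, oriented Riemannian three-manifold. We write $|\cdot|$ for volume or area, as appropriate. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. Subsets of $M$ are measurable, and are identified when they differ by a null set.
\end{notation}

\subsection{Perimeter and width}
We write $P(E)$ for the perimeter of $E$ in $M$, and we use the standard compactness, lower semicontinuity, and coarea properties of perimeter \cite{Maggi}. We also need the inequalities
\begin{equation}\label{eq:sub}
P(E\cap F)+P(E\cup F)\leq P(E)+P(F),\qquad
P(E\setminus F)+P(F\setminus E)\leq P(E)+P(F).
\end{equation}
The second is the first applied to $E$ and $F^c$.

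If $N$ is a compact manifold with smooth boundary, then $P_N(E)$ denotes the perimeter of $E$ in the interior of $N$. When $E\subset N\subset M$ we have
\begin{equation}\label{eq:trace}
P(E)=P_N(E)+T(E),
\end{equation}
where $T(E)$ is the area of the trace of $E$ on $\partial N$. The function $T$ is additive on disjoint sets, and $T(N)=P(N)$.

\begin{definition}\label{def:width}
A \emph{sweepout} of $M$ is a family $(E_t)_{t\in[0,1]}$ of sets of finite perimeter, continuous in $L^1$, with $E_0=\emptyset$ and $E_1=M$. The \emph{width} $W(M,g)$ is the infimum of $\sup_tP(E_t)$ over all sweepouts.
\end{definition}

The following is the basic result of Almgren--Pitts theory \cite{Pitts}. See \cite{Zhou} for the passage from sweepouts as above to the discrete ones used by Pitts.

\begin{theorem}\label{thm:AP}
$M$ contains a smooth, closed, embedded minimal surface of area at most $W(M,g)$.
\end{theorem}

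It will be easier to construct sweepouts which are allowed to take small jumps.

\begin{definition}
Let $\delta>0$. A \emph{$\delta$-chain} is a finite sequence of sets $E_0,\dots,E_k$ with $|E_{i-1}\sd E_i|<\delta$ for all $i$. Its \emph{height} is $\max_iP(E_i)$. We let $w_\delta(E)$ be the infimum of the heights of $\delta$-chains from $\emptyset$ to $E$.
\end{definition}

Clearly $P(E)\leq w_\delta(E)$. If a $\delta$-chain of height at most $q$ joins $E$ to $F$, then $w_\delta(F)\leq\max\{w_\delta(E),q\}$. By first building $E$, and then taking the union of $E$ with each member of a chain for $F$, we also get
\begin{equation}\label{eq:union}
w_\delta(E\cup F)\leq\max\{w_\delta(E),\,P(E)+w_\delta(F)\}\leq w_\delta(E)+w_\delta(F).
\end{equation}
Little is lost by allowing jumps, as the next lemma shows. It is proved in the Appendix.

\begin{lemma}\label{lem:interp}
We have $W(M,g)\leq2\liminf_{\delta\to0}w_\delta(M)$.
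\end{lemma}

\subsection{Local minimizers of perimeter}

\begin{definition}
A set $\Omega\subset M$ of finite perimeter is a \emph{$\delta$-minimizer} if $P(\Omega)\leq P(F)$ whenever $|\Omega\sd F|<\delta$.
\end{definition}

Both $\emptyset$ and $M$ are $\delta$-minimizers. Any $\delta$-minimizer minimizes perimeter in small balls. By the regularity theory for such sets \cite{Maggi}, we may take it to be a compact submanifold whose boundary is a smooth, embedded, two-sided, stable minimal surface.

Suppose that $R_g\geq-K$ with $K\geq0$, and let $S$ be a component of $\partial\Omega$ of genus $\gamma$. As in Schoen--Yau \cite{SY}, the stability inequality for the constant function, the Gauss equation, and the Gauss--Bonnet theorem give
\begin{equation}\label{eq:genus}
2\pi(2\gamma-2)\leq\tfrac12K|S|.
\end{equation}

\subsection{Harmonic functions and Stern's inequality}
Let $N$ be a compact, connected, oriented three-manifold whose boundary is minimal or empty. Let $h$ be a smooth function on $N$, and let $I$ be an open interval such that on $h^{-1}(I)$ the function $h$ is harmonic and satisfies the Neumann condition. For a regular value $t\in I$ we set
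\begin{equation}
\Sigma_t=h^{-1}(t),\qquad A(t)=\int_{\Sigma_t}|\nabla h|^2,\qquad \nu=\frac{\nabla h}{|\nabla h|}.
\end{equation}
The divergence theorem applied to $|\nabla h|\nabla h$ shows that $A$ extends to a locally absolutely continuous function on $I$, with $A'(t)=\int_{\Sigma_t}\partial_\nu|\nabla h|$.

We use Stern's inequality in the form given in \cite[Proposition 4.2]{BKKS}, see also \cite{BrSt}. The term involving the mean curvature of $\partial N$ vanishes in our setting.

\begin{theorem}[Stern's inequality]\label{thm:stern}
For regular values $t_1<t_2$ in $I$ we have
\begin{equation}
A'(t_2)-A'(t_1)\geq\int_{t_1}^{t_2}\left(\frac12\int_{\Sigma_t}\left(\frac{|\nabla^2h|^2}{|\nabla h|^2}+R_g\right)-2\pi\chi(\Sigma_t)\right)dt.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:ode}
Suppose that $m,\omega\geq0$ are constants with $2\pi\chi(\Sigma_t)\leq m+\omega|\Sigma_t|$ for all regular $t\in I$. Let $\tau=t+\mathrm{const}$ be positive on $I$. Then, in the sense of distributions,
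\begin{equation}\label{eq:ode}
A''-\frac3\tau A'+\frac3{\tau^2}A\geq-m-\int_{\Sigma_t}\varrho,\qquad\text{where }\varrho=\tfrac12R_g^-+\omega.
\end{equation}
\end{corollary}

\begin{proof}
The refined Kato inequality gives $|\nabla^2h|^2\geq\frac32|\nabla|\nabla h||^2$. Since $\frac34x^2\geq3xy-3y^2$ for all real $x$ and $y$, on $\Sigma_t$ we have
\begin{equation}
\frac{|\nabla^2h|^2}{2|\nabla h|^2}\geq\frac34\left(\frac{\partial_\nu|\nabla h|}{|\nabla h|}\right)^2\geq\frac3\tau\,\partial_\nu|\nabla h|-\frac3{\tau^2}|\nabla h|^2.
\end{equation}
Now integrate over $\Sigma_t$ and apply Theorem \ref{thm:stern}.
\end{proof}

To use this we must control the Euler characteristic. The level sets we meet will be of the following type.

\begin{definition}
A \emph{simple cut} of $N$ is a compact, two-sided, properly embedded surface $\Sigma$ such that $N\setminus\Sigma$ has exactly two components, and every component of $\Sigma$ borders both of them.
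\end{definition}

Recall that $b(M)$ is also the largest number of disjoint embedded spheres in $M$ whose union has connected complement.

\begin{lemma}\label{lem:euler}
Let $N\subset M$ be a compact connected three-dimensional submanifold whose boundary components have genera $\gamma_j$. Then every simple cut $\Sigma$ of $N$ satisfies
\begin{equation}
\chi(\Sigma)\leq2+2b(M)+\sum_j(2\gamma_j-2)_+.
\end{equation}
\end{lemma}

\begin{proof}
We close up $\Sigma$ inside an exterior collar $\partial N\times[0,1]\subset M$. Let $U$ be the closure of one side of $\Sigma$, and let $S_0=U\cap\partial N$. If some curve of $\partial S_0$ bounds a disc in $\partial N$, choose an innermost such disc and replace $S_0$ by its symmetric difference with that disc. Repeating this gives subsurfaces $S_0,\dots,S_k$ such that no curve of $\partial S_k$ bounds a disc. Put
\begin{equation}
\widehat U=U\cup\bigcup_{i=0}^kS_i\times\left[\tfrac i{k+1},\tfrac{i+1}{k+1}\right],
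\end{equation}
and let $\widehat\Sigma$ be the union of the components of $\partial\widehat U$ which meet $\Sigma$. After rounding corners, $\widehat\Sigma$ is a closed oriented surface. It is obtained from $\Sigma$ by attaching $k$ discs, together with the components of $S_k$ that have nonempty boundary.

No curve of $\partial S_k$ lies on a sphere. On a component of $\partial N$ which contains such curves, each piece into which they divide it has $\chi\leq0$, and these Euler characteristics add up to $2-2\gamma_j$. Therefore
\begin{equation}
\chi(\widehat\Sigma)\geq\chi(\Sigma)-\sum_j(2\gamma_j-2)_+.
\end{equation}

Fix a component $C_0$ of $\widehat\Sigma$. The two sides of any other component can be joined by a path in $N$ which crosses $\widehat\Sigma$ only once, at a point of $C_0$, because both sides of $\Sigma$ are connected. So the spherical components other than $C_0$ have connected complement in $M$. Hence there are at most $b(M)$ of them, and $\chi(\widehat\Sigma)\leq2+2b(M)$.
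\end{proof}

\subsection{Tangles}
A large isoperimetric constant sorts the sets of small perimeter into negligible ones and dominant ones. The next definition keeps only this sorting, and forgets that it came from volume.

\begin{definition}
Let $N$ be a compact Riemannian three-manifold, possibly with boundary, and let $a>0$. A \emph{tangle of order $a$} is a family $\cT$ of sets $E\subset N$ with $P_N(E)\leq a$ such that, for some $\delta>0$, the following hold:
\begin{enumerate}
\item[(T1)] $\emptyset\in\cT$ and $N\notin\cT$;
\item[(T2)] if $E\in\cT$, $P_N(F)\leq a$, and $|E\sd F|<\delta$, then $F\in\cT$;
\item[(T3)] if $E$ and $F$ are disjoint and $P_N(E),P_N(F)\leq a$, then one of them lies in $\cT$;
\item[(T4)] if $E,F\in\cT$ and $P_N(E\cup F)\leq a$, then $E\cup F\in\cT$.
\end{enumerate}
\end{definition}

For example, if $\ison_1(M,g)>4a/|M|$, then the sets with $P(E)\leq a$ and $|E|\leq|M|/4$ form a tangle.

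If $N$ is disconnected, then by (T1) and (T4) some component of $N$ does not lie in $\cT$. The members of $\cT$ contained in that component form a tangle in it, of the same order.

\section{From tangles to harmonic functions}\label{sec:harmonic}

In this section we show that a tangle produces a harmonic function whose level sets are simple cuts, and whose gradient is controlled on the lowest level sets. Curvature plays no role yet. The idea is to inject a unit flux near a point, and to let it be absorbed along a free boundary at the rate $1/a$ per unit area. We push the free boundary out as far as we can while the region it encloses stays in the tangle.

\begin{proposition}\label{prop:harmonic}
Let $N$ be a compact connected three-manifold which carries a tangle of order $a$, and put $\lambda=2/a$. For every sufficiently small $\rho>0$ there is a smooth function $h$ on $N$ with the following properties, where $\eps=\lambda\rho$ and $I=(\eps,c/\rho)$.
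\begin{enumerate}
\item On $h^{-1}(I)$ the function $h$ is harmonic and satisfies the Neumann condition.
\item For each regular value $t\in I$ the level set $\Sigma_t$ is a simple cut, and $\int_{\Sigma_t}|\nabla h|=1$.
\item $|\nabla h|\leq C\lambda$ on $\{h\leq2\eps\}$.
\item $|\nabla h|\leq C'\rho^{-9/4}$ on $N$, where $C'$ depends only on $N$ and $\lambda$.
\end{enumerate}
\end{proposition}

Let $\cT$ be the tangle, with its constant $\delta$, and assume that $\rho<\lambda\delta/4$. Fix an interior point $p$ and a smooth function $f$ supported in $B_\rho(p)$, with $0\leq f\leq C\rho^{-3}$ and $\int f=1$. Fix also a smooth function $\beta_0:\R\to[0,1]$ which is supported in $(0,1)$ and equals $1$ on $[\frac14,\frac34]$, and set
\begin{equation}
\beta(t)=\frac\lambda\rho\,\beta_0\left(\frac t\eps\right).
\end{equation}

\begin{definition}
A \emph{subsolution} is a function $v\in W^{1,2}(N)$ such that $v\geq0$ and
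\begin{equation}\label{eq:subsol}
\int_N\langle\nabla v,\nabla\phi\rangle+\beta(v)\phi\leq\int_Nf\phi\qquad\text{for all }0\leq\phi\in W^{1,2}(N).
\end{equation}
A level $t\in(\frac\eps4,\frac{3\eps}4)$ is \emph{admissible} for $v$ if $P_N(\{v>t\})\leq a$. We call $v$ \emph{small} if $\{v>t\}\in\cT$ for some admissible level $t$.
\end{definition}

\begin{lemma}\label{lem:small}
Every subsolution has an admissible level. If $v$ is a small subsolution and $v'$ is a subsolution with $\|v-v'\|_{L^1}\leq\delta\eps/4$, then $\{v'>t'\}\in\cT$ for every level $t'$ admissible for $v'$.
\end{lemma}

\begin{proof}
Let $L(v)=\{\frac\eps4\leq v\leq\frac{3\eps}4\}$. Taking $\phi=1$ in \eqref{eq:subsol} gives $\int\beta(v)\leq1$, so that $|L(v)|\leq\rho/\lambda<\delta/4$. Taking $\phi=\min\{(v-\frac\eps4)_+,\frac\eps2\}$ gives $\int_{L(v)}|\nabla v|^2\leq\eps/2$. By the coarea formula,
\begin{equation}
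\frac2\eps\int_{\eps/4}^{3\eps/4}P_N(\{v>t\})\,dt\leq\frac2\eps\left(\frac\eps2\cdot\frac\rho\lambda\right)^{1/2}=\frac{\sqrt2}\lambda<a.
\end{equation}
This proves the first claim. For the second, note that $\{v>t\}\sd\{v'>t'\}$ is contained in
\begin{equation}
L(v)\cup L(v')\cup\{|v-v'|\geq\eps/2\}.
\end{equation}
This set has volume less than $\delta$, so (T2) applies.
\end{proof}

\begin{lemma}\label{lem:maximal}
There is a small subsolution $h$ such that the only small subsolution $v\geq h$ is $h$ itself. It is smooth, and it solves
\begin{equation}\label{eq:pde}
\Delta h=\beta(h)-f\quad\text{in }N,\qquad\partial_nh=0\quad\text{on }\partial N.
\end{equation}
\end{lemma}

\begin{proof}
The zero function is a small subsolution. If $v$ is any small subsolution, then $|\{v\leq\eps\}|\geq\delta$, since otherwise (T2) would put $N$ in $\cT$. Also $\int|\nabla v|^2\leq\int fv$ by \eqref{eq:subsol}. By the Poincar\'e inequality, the small subsolutions therefore form a bounded subset of $W^{1,2}(N)$.

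Starting from $v_1=0$, choose small subsolutions $v_{k+1}\geq v_k$ such that $\int v_{k+1}$ is within $1/k$ of the supremum of $\int v$ over small subsolutions $v\geq v_k$. The sequence converges to some $h$, strongly in $L^2$ and weakly in $W^{1,2}$. The limit is a subsolution, it is small by Lemma \ref{lem:small}, and it is maximal by construction.

Now take $\kappa\geq\max\{\mathrm{Lip}(\beta),4/(\delta\eps)\}$, and let $v$ solve the Neumann problem
\begin{equation}
\kappa v-\Delta v=\kappa h-\beta(h)+f.
\end{equation}
Since $h$ is a subsolution, the weak maximum principle gives $v\geq h$. It follows that
\begin{equation}
-\Delta v+\beta(v)=f-\kappa(v-h)+\beta(v)-\beta(h)\leq f,
\end{equation}
so $v$ is a subsolution. Integrating the equation for $v$ gives $\int(v-h)\leq1/\kappa$, so $v$ is small by Lemma \ref{lem:small}. Thus $v=h$, which is \eqref{eq:pde}. Smoothness follows from elliptic regularity.
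\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:harmonic}]
Let $h$ be as in Lemma \ref{lem:maximal}. We take $\rho$ so small that, after rescaling by $\rho^{-1}$, each ball of radius $3\rho$ in $N$ is close in $C^3$ to a Euclidean ball, or to the intersection of a Euclidean ball with a half-space.

On $B_{3\rho}(p)$ we have $h\geq0$ and $-\Delta h\geq f-\lambda/\rho$. Comparison with the Dirichlet Green's function of this ball gives $h\geq2c/\rho-C\lambda\rho$ on $B_{2\rho}(p)$. For small $\rho$ we conclude that
\begin{equation}\label{eq:pole}
h>c/\rho>2\eps\qquad\text{on }B_{2\rho}(p).
\end{equation}
So both $f$ and $\beta(h)$ vanish on $h^{-1}(I)$, which proves (1).

Let $s\in I$ be a regular value. Integrating \eqref{eq:pde} over $\{h>s\}$ gives $\int_{\Sigma_s}|\nabla h|=1$. By the maximum principle every component of $\{h>s\}$ meets the support of $f$, so \eqref{eq:pole} shows that $\{h>s\}$ is connected. The set $\{h<s\}$ is nonempty because $h$ is small.

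Suppose that $\{h<s\}$ has two distinct components $Y_1$ and $Y_2$. Let $t$ be admissible for $h$, and put $Z_i=Y_i\cap\{h\leq t\}$. Since $t<s$, the number $P_N(Z_i)$ is the perimeter of $\{h>t\}$ within $Y_i$, and so it is at most $a$. By (T3) we may assume that $Z_1\in\cT$. Define $v=s$ on $Y_1$, and $v=h$ elsewhere. Since $\beta(s)=0$ and $f=0$ on $Y_1$, for $\phi\geq0$ we have
\begin{equation}
\int_N\langle\nabla v,\nabla\phi\rangle+\beta(v)\phi=\int_Nf\phi-\int_{\Sigma_s\cap\overline Y_1}|\nabla h|\,\phi\leq\int_Nf\phi.
\end{equation}
So $v$ is a subsolution. Moreover $\{v>t\}=\{h>t\}\cup Z_1$ has relative perimeter at most $a$, and it lies in $\cT$ by (T4). Hence $v$ is small, which contradicts the maximality of $h$. This proves (2).

If $h(x)\leq2\eps$, then $B_\rho(x)$ misses the support of $f$ by \eqref{eq:pole}. On this ball we have $h\geq0$ and $|\Delta h|\leq\eps/\rho^2$. The Harnack inequality and the gradient estimate, in their versions for Neumann data if the ball meets $\partial N$, give
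\begin{equation}
|\nabla h(x)|\leq C\,\frac{h(x)+\eps}\rho\leq C\lambda.
\end{equation}
This is (3). Finally, $\|\Delta h\|_{L^4}\leq C'\rho^{-9/4}$ by \eqref{eq:pde}. So (4) follows from the $W^{2,4}$ estimate for the Neumann problem and the Sobolev embedding.
\end{proof}

\section{$L^3$ estimates and the order of a tangle}\label{sec:L3}

We now bring in the scalar curvature. Throughout this section $N$ is compact, connected, and oriented, and its boundary is minimal or empty. We assume that there are constants $m\geq1$ and $\omega\geq0$ such that
\begin{equation}\label{eq:hyp}
2\pi\chi(\Sigma)\leq m+\omega|\Sigma|\qquad\text{for every simple cut }\Sigma\text{ of }N,
\end{equation}
and we set
\begin{equation}
\varrho=\tfrac12R_g^-+\omega,\qquad\Theta=m+\int_N\varrho^{3/2}.
\end{equation}

The $L^2$ norm of the gradient of $h$ between two levels is determined by the flux. The following lemma gives the matching $L^3$ bound.

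\begin{lemma}\label{lem:L3}
Suppose that $N$ carries a tangle of order $a$. Let $h$ be as in Proposition \ref{prop:harmonic}, let $t_0\in(\eps,2\eps)$ be a regular value, and put $s=(\lambda/\Theta)^{1/2}$. If $\rho$ is small enough, then
\begin{equation}
\int_{\{t_0<h<t_0+s\}}|\nabla h|^2=s\qquad\text{and}\qquad\int_{\{t_0<h<t_0+s\}}|\nabla h|^3\leq C\Theta s^3.
\end{equation}
\end{lemma}

\begin{proof}
The number $s$ does not depend on $\rho$, so we may assume that $\eps<s$ and $2s\leq L$, where $L=c/(4\rho)$. The first statement then follows from the coarea formula.

For the second we test \eqref{eq:ode}, with $\tau=t-t_0+s$, against a suitable weight. Let
\begin{equation}
z(\tau)=\tau^{-3/2}-s^{1/2}\tau^{-2}\quad\text{for }\tau\geq s,\qquad z(\tau)=0\quad\text{for }\tau<s.
\end{equation}
Then $0\leq z\leq\tau^{-3/2}$, and in the sense of distributions
\begin{equation}\label{eq:weight}
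z''+\frac3\tau z'=\tfrac12s^{-5/2}\,\delta_{\tau=s}-\tfrac34\tau^{-7/2}\,\mathbf 1_{\tau>s}.
\end{equation}
Let $\zeta:\R\to[0,1]$ be a fixed smooth function which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and set $\psi=z(\tau)\zeta(\tau/L)$. As a function of $t$, this is compactly supported in $I$. Since $A$ is continuous, we may test \eqref{eq:ode} against mollifications of $\psi$ and pass to the limit. This gives
\begin{equation}\label{eq:tested}
\int A\left(\psi''+\frac3\tau\psi'\right)dt\geq-m\int\psi\,dt-\int_N\psi\,\varrho\,|\nabla h|.
\end{equation}

By Proposition \ref{prop:harmonic} we have $A(t_0)\leq C\lambda$, and $A\leq C'\rho^{-9/4}$ throughout $I$. The terms in \eqref{eq:tested} which contain derivatives of $\zeta$ therefore contribute at most $CL^{-5/2}C'\rho^{-9/4}=O(\rho^{1/4})$. Define
\begin{equation}
X=\int_{t>t_0}\zeta(\tau/L)\,\tau^{-7/2}A\,dt=\int_{\{h>t_0\}}\zeta(\tau/L)\,\tau^{-7/2}|\nabla h|^3.
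\end{equation}
We have $\int\psi\,dt\leq2s^{-1/2}$, and $\psi^3\leq s^{-1}\zeta(\tau/L)\tau^{-7/2}$. Thus \eqref{eq:weight}, \eqref{eq:tested}, and H\"older's inequality yield
\begin{equation}
\tfrac34X\leq C\lambda s^{-5/2}+2ms^{-1/2}+\|\varrho\|_{L^{3/2}}\,s^{-1/3}X^{1/3}+O(\rho^{1/4}).
\end{equation}
By Young's inequality the third term on the right is at most $\frac14X+Cs^{-1/2}\int\varrho^{3/2}$. Since $\lambda=\Theta s^2$, for small $\rho$ we obtain $X\leq C\Theta s^{-1/2}$. The integral we wish to estimate is at most $(2s)^{7/2}X$, so the result follows.
\end{proof}

\begin{theorem}\label{thm:order}
If $N$ satisfies \eqref{eq:hyp} and carries a tangle of order $a$, then
\begin{equation}
a\leq C\,|N|^{2/3}\,\Theta^{1/3}.
\end{equation}
\end{theorem}

\begin{proof}
Lemma \ref{lem:L3} and H\"older's inequality give $s\leq(C\Theta s^3)^{2/3}|N|^{1/3}$. Equivalently, $s^{-1}\leq C\Theta^{2/3}|N|^{1/3}$. Since $a=2/(\Theta s^2)$, the result follows.
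\end{proof}

\section{Sweeping out local minimizers}\label{sec:sweep}

Theorem \ref{thm:order} lets us cut a manifold once with small area. To obtain a sweepout we must keep cutting, and the pieces must have minimal boundary for the theorem to apply again. The first lemma arranges this. Throughout this section we fix $\delta>0$ and write $w=w_\delta$.

\begin{lemma}\label{lem:relax}
Let $\Omega$ be a $\delta$-minimizer, and let $E_1,E_2\subset\Omega$ be disjoint sets of finite perimeter. Then there are disjoint $\delta$-minimizers $E_1',E_2'\subset\Omega$ such that $E_i'$ is joined to $E_i$ by a $\delta$-chain of height $P(E_i)$.
\end{lemma}

\begin{proof}
Consider all pairs $(F_1,F_2)$ of disjoint subsets of $\Omega$ such that $F_i$ is joined to $E_i$ by a $\delta$-chain of height $P(E_i)$. This collection is compact in $L^1\times L^1$, because perimeter is lower semicontinuous and a chain may be extended by one step to reach a limit. Let $(E_1',E_2')$ minimize $P(F_1)+P(F_2)$ in it.

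Suppose that $|F\sd E_1'|<\delta$ and $P(F)<P(E_1')$. Since $|F\setminus\Omega|<\delta$, we have $P(F\cup\Omega)\geq P(\Omega)$, and so $P(F\cap\Omega)\leq P(F)$ by \eqref{eq:sub}. We may therefore assume that $F\subset\Omega$. By \eqref{eq:sub} again,
\begin{equation}
P(F\setminus E_2')+P(E_2'\setminus F)<P(E_1')+P(E_2').
\end{equation}
So either $P(F\setminus E_2')<P(E_1')$ or $P(E_2'\setminus F)<P(E_2')$. In the first case consider the pair $(F\setminus E_2',E_2')$, and in the second the pair $(E_1',E_2'\setminus F)$. Each differs from $(E_1',E_2')$ by volume less than $\delta$. So in either case we have found a pair in the collection with smaller total perimeter, which is impossible. Thus $E_1'$ is a $\delta$-minimizer, and by symmetry so is $E_2'$.
\end{proof}

We call $(E_1',E_2')$ a \emph{relaxation} of $(E_1,E_2)$. Observe that
\begin{equation}\label{eq:relax}
P(E_i')\leq P(E_i),\qquad w(E_i)\leq\max\{P(E_i),w(E_i')\}.
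\end{equation}
The next lemma shows how the absence of a sweepout gives rise to a tangle.

\begin{lemma}\label{lem:tangle}
Let $\Omega$ be a $\delta$-minimizer and let $a,q>0$. Suppose that every $E\subset\Omega$ with $P_\Omega(E)\leq a$ satisfies
\begin{equation}
P(E)\leq q\qquad\text{and}\qquad\min\{w(E),w(\Omega\setminus E)\}\leq q.
\end{equation}
If $w(\Omega)>3q$, then $\Omega$ carries a tangle of order $a$.
\end{lemma}

\begin{proof}
Let $\cT$ consist of those $E\subset\Omega$ with $P_\Omega(E)\leq a$ and $w(E)\leq q$. Then (T1) and (T2) are immediate. If (T3) failed for $E$ and $F$, then $\Omega$ would be the union of $\Omega\setminus E$ and $\Omega\setminus F$, both having $w\leq q$. If (T4) failed, then $\Omega$ would be the union of $E$, $F$, and $\Omega\setminus(E\cup F)$, all having $w\leq q$. By \eqref{eq:union}, either case contradicts $w(\Omega)>3q$.
\end{proof}

For the rest of this section we assume that $R_g\geq-K$, where $K\geq0$.

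\begin{lemma}\label{lem:notangle}
There is an absolute constant $C_0$ with the following property. Set
\begin{equation}
\alpha(V)=C_0\left((1+b(M))^{1/3}V^{2/3}+\sqrt K\,V\right).
\end{equation}
Then no nonempty $\delta$-minimizer $\Omega$ carries a tangle of order $\alpha(|\Omega|)+P(\Omega)/100$.
\end{lemma}

\begin{proof}
Write $V=|\Omega|$ and $P=P(\Omega)$. If $\Omega$ carries a tangle of order $a$, then so does one of its components $N$. By Lemma \ref{lem:euler} and \eqref{eq:genus}, this component satisfies \eqref{eq:hyp} with $\omega=0$ and $m=4\pi(1+b(M))+KP/2$. Theorem \ref{thm:order} gives
\begin{equation}
a\leq CV^{2/3}\left(1+b(M)+KP+K^{3/2}V\right)^{1/3}.
\end{equation}
By Young's inequality, $CV^{2/3}(KP)^{1/3}\leq P/100+C\sqrt K\,V$. So $a<\alpha(V)+P/100$ if $C_0$ is large enough.
\end{proof}

We can now sweep out every $\delta$-minimizer. When its boundary is large we cut so as to divide the boundary. When its boundary is small we cut so as to divide the volume. In both cases the larger piece is built first, which prevents the areas from accumulating.

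\begin{proposition}\label{prop:induction}
Every $\delta$-minimizer $\Omega$ satisfies
\begin{equation}\label{eq:induction}
w(\Omega)\leq8\max\{P(\Omega),18\alpha(|\Omega|)\}+54\alpha(|\Omega|).
\end{equation}
\end{proposition}

\begin{proof}
If $|\Omega|<\delta$, then $w(\Omega)=P(\Omega)$. So we may assume that $|\Omega|\geq\delta$, and by induction that \eqref{eq:induction} holds for all $\delta$-minimizers of volume at most $|\Omega|-\delta$. We abbreviate
\begin{equation}
P=P(\Omega),\qquad\alpha=\alpha(|\Omega|),\qquad a=\alpha+\frac P{100},\qquad q=\max\left\{\frac{7P}8,18\alpha\right\}.
\end{equation}
Call a partition $\Omega=E_1\sqcup E_2$ \emph{good} if $P(E_i)\leq q$ for $i=1,2$, and it has a relaxation with $|E_i'|\leq|\Omega|-\delta$ for $i=1,2$.

We first show that a good partition yields \eqref{eq:induction}. The sets $E_i'$ are disjoint, so we may assume that $|E_2'|\leq|\Omega|/2$. Then $\alpha(|E_2'|)\leq2^{-2/3}\alpha\leq\frac23\alpha$. By \eqref{eq:relax} and the inductive hypothesis,
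\begin{equation}
w(E_1)\leq8q+54\alpha,\qquad w(E_2)\leq8q+36\alpha.
\end{equation}
Hence \eqref{eq:union} gives $w(\Omega)\leq\max\{8q+54\alpha,\,9q+36\alpha\}$. For either possible value of $q$, this is at most the right side of \eqref{eq:induction}.

Suppose next that $P\geq16\alpha$, so that $a\leq P/8$. We claim that there is a set $E\subset\Omega$ with
\begin{equation}\label{eq:balanced}
P_\Omega(E)\leq a\qquad\text{and}\qquad\frac P4<T(E)<\frac{3P}4.
\end{equation}
Assume not, and let $\cT$ consist of those $E$ with $P_\Omega(E)\leq a$ and $T(E)\leq P/4$. Then (T1), (T3), and (T4) follow from the additivity of $T$ and the failure of \eqref{eq:balanced}. To check (T2), let $E\in\cT$, and let $F\subset\Omega$ satisfy $P_\Omega(F)\leq a$ and $|E\sd F|<\delta$. Put $Z=F\setminus E$. Since $\Omega$ is a $\delta$-minimizer, \eqref{eq:trace} gives
\begin{equation}
P\leq P(\Omega\setminus Z)=P_\Omega(Z)+P-T(Z).
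\end{equation}
So $T(Z)\leq P_\Omega(Z)\leq2a$, and $T(F)\leq P/2$. As \eqref{eq:balanced} fails for $F$, we get $F\in\cT$. Thus $\cT$ is a tangle of order $a$. This contradicts Lemma \ref{lem:notangle} and proves the claim.

For $E$ as in \eqref{eq:balanced}, both $E$ and $\Omega\setminus E$ have perimeter at most $3P/4+a\leq7P/8$. The two sets in a relaxation then have perimeter less than $P$. Since $\Omega$ is a $\delta$-minimizer, each of them differs from $\Omega$ by volume at least $\delta$. So this partition is good, and we are done in this case.

Finally, suppose that $P<16\alpha$, so that $a<2\alpha$ and $q=18\alpha$. We may assume that there is no good partition. Let $E\subset\Omega$ satisfy $P_\Omega(E)\leq a$. Then both $E$ and $\Omega\setminus E$ have perimeter at most $a+P\leq q$. In a relaxation of this pair, one of the two sets must have volume greater than $|\Omega|-\delta$, so the other has volume less than $\delta$. By \eqref{eq:relax} it follows that $\min\{w(E),w(\Omega\setminus E)\}\leq q$. Lemmas \ref{lem:tangle} and \ref{lem:notangle} now show that $w(\Omega)\leq3q=54\alpha$.
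\end{proof}

\section{Width and minimal surfaces}

Taking $\Omega=M$ in Proposition \ref{prop:induction} gives $w_\delta(M)\leq198\,\alpha(|M|)$ for every $\delta>0$. Together with Lemma \ref{lem:interp}, this proves the width estimate under a pointwise hypothesis.

\begin{theorem}\label{thm:pointwise}
If $R_g\geq-K$, where $K\geq0$, then
\begin{equation}
W(M,g)\leq C\left((1+b(M))^{1/3}|M|_g^{2/3}+\sqrt K\,|M|_g\right).
\end{equation}
\end{theorem}

Enlarging a metric can only increase its width. The following lemma uses this to reduce an integral hypothesis to a pointwise one.

\begin{lemma}\label{lem:conformal}
Let $V=|M|_g$, $Y=1+\int_M(R_g^-)^{3/2}\,dV_g$, and $K=(Y/V)^{2/3}$. Then there is a smooth metric $\tilde g\geq g$ with $R_{\tilde g}\geq-K$ and $|M|_{\tilde g}\leq3V$.
\end{lemma}

\begin{proof}
Choose a smooth function $u\geq R_g^-$ with $\int u^{3/2}\leq Y$, so that $\|u\|_{L^{3/2}}\leq KV^{2/3}$. The equation
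\begin{equation}\label{eq:conf}
-8\Delta\varphi+K\varphi^5=u\varphi+K
\end{equation}
has the constant $1$ as a subsolution, and any large constant as a supersolution. It therefore has a smooth solution $\varphi\geq1$. For $\tilde g=\varphi^4g$ we find
\begin{equation}
R_{\tilde g}=\varphi^{-5}(-8\Delta\varphi+R_g\varphi)=\varphi^{-5}\bigl((u+R_g)\varphi+K\bigr)-K\geq-K.
\end{equation}
Let $x=V^{-1}\int\varphi^6=|M|_{\tilde g}/V\geq1$. Multiplying \eqref{eq:conf} by $\varphi$, integrating, and using H\"older's inequality gives $x\leq x^{1/3}+x^{1/6}\leq2x^{1/3}$. Hence $x\leq2^{3/2}<3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:width}]
With the notation of Lemma \ref{lem:conformal}, Theorem \ref{thm:pointwise} gives
\begin{equation}
W(M,g)\leq W(M,\tilde g)\leq CV^{2/3}\left((1+b(M))^{1/3}+Y^{1/3}\right),
\end{equation}
which is the desired estimate.
\end{proof}

For the least area of a minimal surface there is no need to count spheres. A lower bound on $\MinA$ already limits the number of components of a simple cut.

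\begin{proof}[Proof of Theorem \ref{thm:mina}]
Let $\sigma=\MinA(M,g)$. It is positive by the monotonicity formula, and $\sigma\leq W(M,g)$ by Theorem \ref{thm:AP}. Put $a=\sigma/7$. By Lemma \ref{lem:interp} we may fix $\delta>0$ with $w_\delta(M)>3a$.

The only $\delta$-minimizers with perimeter at most $a$ are $\emptyset$ and $M$. So if $P(E)\leq a$, then one of the two sets in a relaxation of $(E,M\setminus E)$ is empty, and $\min\{w_\delta(E),w_\delta(M\setminus E)\}\leq a$. By Lemma \ref{lem:tangle}, $M$ carries a tangle of order $a$.

If a simple cut $\Sigma$ of $M$ is disconnected, then each of its components is nonseparating, and so is nontrivial in $H_2(M;\mathbb Z)$. Minimizing area in its homology class produces a smooth embedded minimal surface, so each component has area at least $\sigma$. In all cases $\chi(\Sigma)\leq2+2|\Sigma|/\sigma$. Thus \eqref{eq:hyp} holds with $m=4\pi$ and $\omega=4\pi/\sigma$, and Theorem \ref{thm:order} gives
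\begin{equation}
\sigma\leq C|M|^{2/3}\left(1+\int_M(R_g^-)^{3/2}+\frac{|M|}{\sigma^{3/2}}\right)^{1/3}.
\end{equation}
If $|M|\leq\sigma^{3/2}$, then the last term in the parentheses is at most $1$ and we are done. Otherwise $\sigma<|M|^{2/3}$, and the result is clear.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:collapse} and \ref{cor:ison}]
The first is Theorem \ref{thm:mina} with $R_g^-=0$, applied to a component of $M$. For the second, every sweepout contains a set of volume $|M|/2$. So $\ison_{3/2}(M,g)\leq W(M,g)(|M|/2)^{-2/3}$, and we apply Theorem \ref{thm:width}.
\end{proof}

\begin{remark}\label{rem:sharp}
The same observation gives $W(M,g)\geq\frac12\ison_1(M,g)|M|$. Standard expanders then show that the exponent $1/3$ in Theorem \ref{thm:width} cannot be lowered for either term.

Congruence covers of a closed arithmetic hyperbolic three-manifold have unbounded volume and Cheeger constants bounded below, see \cite{Lac}. For them $b(M)=0$, and both sides of the inequality are comparable to $|M|$.

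For the topological term, give $\Sp^3$ minus three balls a metric of positive scalar curvature which is a product near three isometric round boundary spheres \cite{GL}. Glue $n$ copies together in the pattern of a cubic expander graph. The result has $R_g>0$, volume proportional to $n$, and $b(M)=n/2+1$. Its Cheeger constant is bounded below, by the usual comparison with the graph \cite{Brooks}. So both sides are comparable to $n$.
\end{remark}

\section{Appendix}

\subsection{From chains to sweepouts}
For completeness we include the interpolation argument. It is a version of the grid construction in \cite{Guth}.

\begin{proof}[Proof of Lemma \ref{lem:interp}]
Embed $M$ isometrically in some $\R^n$. We write $C_M$ for constants depending on $M$ and the embedding. It suffices to prove the following for small $\delta$: if $E$ and $F$ have finite perimeter and $|E\sd F|<\delta$, then they are joined by an $L^1$-continuous family $E_t$ with
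\begin{equation}\label{eq:interp}
P(E_t)\leq P(E)+P(F)+C_M\delta^{2/3}.
\end{equation}
Indeed, we may then fill in each step of a $\delta$-chain from $\emptyset$ to $M$.

Let $Z$ be the set of points at which $E\sd F$ has density one, and let $\ell=\delta^{1/3}$. By the coarea formula for the coordinate functions, there is a cubical grid of side $\ell$ in $\R^n$ such that the union $S$ of its hyperplanes meets $M$ in a set of volume zero, and
\begin{equation}
\mathcal H^2(S\cap Z)\leq n\delta/\ell=n\delta^{2/3}.
\end{equation}
Call the intersection of $M$ with an open cube of the grid a cell. If $\delta$ is small, each cell lies in a geodesic ball of radius $C_M\ell$, whose concentric spheres have area at most $C_M\ell^2$. Fill the cells one at a time, intersecting the current cell with the growing concentric balls. This gives an $L^1$-continuous family $Q_t$ from $\emptyset$ to $M$, with $\partial Q_t$ contained in the union of $S$ and one such sphere.

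Now set $E_t=(F\cap Q_t)\cup(E\setminus Q_t)$. At a point outside the essential boundaries of $E$ and $F$, each of these two sets has density $0$ or $1$. Such a point can belong to the essential boundary of $E_t$ only if the two densities differ and the point lies on $\partial Q_t$. By Federer's characterization of perimeter,
\begin{equation}
P(E_t)\leq P(E)+P(F)+\mathcal H^2(\partial Q_t\cap Z),
\end{equation}
and \eqref{eq:interp} follows.
\end{proof}

\end{document}
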